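\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tO}{\widetilde O}

\begin{document}
\title[Sampling a zero in quasilinear time]{Sampling a Zero of a Polynomial System in Quasilinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a Gaussian system $f$ of $n$ homogeneous equations of degree $d$ in $n+1$ complex unknowns, with $N$ coefficients, we compute an approximate zero of $f$ with $N(\log N)^{O(1)}$ arithmetic operations on average, uniformly in $n$ and $d$. The zero obtained is almost uniformly distributed among the $d^n$ zeros of $f$. It is reached in polylogarithmically many steps, along a regularized Newton flow which second derivatives make almost volume preserving.
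\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal H$ be the space of systems $f=(f_1,\dots,f_n)$ of $n$ forms of degree $d\ge2$ in $n+1$ complex variables. Its dimension $N=n\binom{n+d}{d}$ is the size of the input. We equip it with the unitarily invariant Gaussian measure, for which
\[
\E f_i(x)\overline{f_j(y)}=\delta_{ij}\langle x,y\rangle^d .
\]
Almost every $f$ has $d^n$ zeros in $\PP^n$. Smale's 17th problem \cite{Sm} concerns the average cost of finding an \emph{approximate zero}, that is, a point from which projective Newton iteration converges immediately and quadratically.

Homotopy methods reach such a point by following a path of pairs (system, zero). Each step costs about $N$ operations, so the question is how many steps are needed. Shub \cite{Sh} bounds this number by $Cd^{3/2}$ times the length of the path in the condition metric, and Dedieu, Malajovich and Shub \cite{DMS} give a step size rule which attains the bound. They ask for paths close to the geodesics of that metric. But the condition number is never below $\sqrt n$, so even a geodesic has length $c\sqrt n$ or more once the zero moves by a distance of order one.

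We obtain a polylogarithmic number of steps by changing both the path and the norm in which steps are measured. Let $b$ and $J$ be the value and the normalized Jacobian of $f$ at $x$. The singular values of $J$ are spaced like $i/\sqrt n$. The regularized Newton direction
\[
v_0=-J^*(JJ^*+\tau^2)^{-1}b,\qquad \tau=k/\sqrt n,
\]
ignores the lowest $k$ of them, and can be followed over distances of order $\sqrt{k/n}$. However it leaves $k$ components of $b$ uncorrected. Its flow distorts volume, and we no longer know the law of the current point, on which an average analysis depends.

We repair this with a small corrector $v_1$. The Hessian of $f$ provides directions along which $J$ changes, on average, by a prescribed matrix. We use them to rotate $J$ against the residual, so that no component of $b$ stays uncorrected. The flow of $v_0+v_1$ then almost preserves volume, while $|b|$ and $\tau$ decrease geometrically.

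In the algorithm below $L=\eta^{-2}(\log N)^{C_0}$, and $C_0,C_1$ are large absolute constants. The field $v_1$ is given in Definition \ref{defs}. The details of steps 2 to 6 are in Section \ref{sec:hom}.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{Algorithm} \textbf{Cooling}

\textsc{Input:} $f\in\mathcal H$, $0<\eta\le1/2$. \qquad \textsc{Output:} an approximate zero of $f$.

Set $\tau_0=N^{10}$. If $n\ge L^7$ set $\tau_1=\sqrt n/L^4$ and $\tau_2=L/\sqrt n$. Otherwise set $\tau_1=\tau_2=1/\sqrt n$.

\textbf{For} $M=L^3,2L^3,4L^3,\dots$, up to $N^{C_1}$, \textbf{repeat} steps 1--5 $\lceil M\log^2N\rceil$ times, leaving both loops at the first acceptance.
\begin{enumerate}
\item[1.] Draw $x$ uniformly in $\PP^n$.
\item[2.] From $\tau=\tau_0$ to $\tau_1$, follow $\dot\tau=-\tau$, $\sqrt d\,\dot x=v_0/(1+b^*(JJ^*+\tau^2)^{-1}b)$.
\item[3.] From $\tau=\tau_1$ to $\tau_2$, follow $\sqrt d\,\dot x=v_0+v_1$, keeping $\tau/|b|$ constant.
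\item[4.] Draw $\beta$ by \eqref{eq:beta}, and a Gaussian $h\in\mathcal H$ conditioned on $\beta h(x)=f(x)$.
\item[5.] Accept $(x,\beta,h)$ with probability $\min(1,W/M)$; see \eqref{eq:W} and \eqref{eq:Wsmall}.
\end{enumerate}
\textbf{Then}
\begin{enumerate}
\item[6.] Follow the zero $x$ of $f-th$ from $t=\beta$ to $0$, in at most $N^{C_1}$ steps.
\item[7.] Return the result if it passes the test of \cite[Theorem 4.1]{DMS}. In every other case run the algorithm of Beltr\'an and Pardo \cite{BP}.
\end{enumerate}
\end{minipage}}
\medskip

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n\ge1$, $d\ge2$ and $0<\eta\le1/2$, the following holds for a Gaussian input $f$.
\begin{enumerate}
\item[1.] Algorithm \textbf{Cooling} almost surely stops, and it returns an approximate zero of $f$.
\item[2.] Its expected number of arithmetic operations is at most $CN(\eta^{-1}\log N)^C$.
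\item[3.] If $p_f(\zeta)$ is the probability, given $f$, that the zero associated with the output is $\zeta$, then
\[
\E\sum_{\zeta:\,f(\zeta)=0}\bigl|p_f(\zeta)-d^{-n}\bigr|\le\eta .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item For fixed $\eta$, the cost is that of reading the input, up to a power of $\log N$. We make no attempt to keep this power small.
\item We count operations on real numbers, square roots and exponentials included. Uniform and Gaussian variables are drawn at unit cost.
\item If $N$ is below an absolute constant, or if $\eta<1/N$, we run the algorithm of \cite{BP} directly. These cases are excluded from now on.
\item The equations must have a common degree, because the proof uses the unitary group acting on the space of equations. We do not treat mixed degrees. Nor do we settle the conjecture of Shub and Smale \cite{SS} on their initial pair.
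\end{itemize}
\end{remark}

We now compare with earlier work. Beltr\'an and Pardo \cite{BP} follow a linear homotopy from a random pair. Their average cost is $O(d^{3/2}nN^2)$, and their output is exactly uniform among the zeros. Step 6 is a very short piece of their homotopy. B\"urgisser and Cucker \cite{BC} and Lairez \cite{La1} gave deterministic versions. Armentano, Beltr\'an, B\"urgisser, Cucker and Shub \cite{AB} lowered the cost to $O(d^{3/2}nN^{3/2})$.

Lairez \cite{La2} obtained $O(n^6d^4N)$ with rigid paths. This is $N^{1+o(1)}$ when both $n$ and $d$ tend to infinity, but not when one of them is bounded. For quadratic systems the best of these bounds is $N^{11/6}$. Paths of length polynomial in $n$ and $d$ were shown to exist by Beltr\'an and Shub \cite{BS7}, by a construction which uses a zero of the target.

Several ideas are borrowed. The direction $v_0$ is that of Levenberg and Marquardt. Step 2 is Moser's flow \cite{Mo} for the K\"ahler forms $dd^c\log(|f(z)|^2+\tau^2|z|^{2d})$. Correcting an annealing process by an auxiliary flow is a device of statistical physics \cite{VJ}. Hessians of random polynomials drive the descent algorithms of Subag \cite{Su} and Montanari and Subag \cite{MS}. Lemma \ref{rigid} is the usual loop equation argument of random matrix theory. The new ingredients are the corrector and the estimate of its divergence.

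Section \ref{sec:def} contains the definitions. Section \ref{sec:var} shows that the vector field is analytic on a large neighborhood of a typical point. Section \ref{sec:div} bounds its divergence. Theorem \ref{main} is proved in Section \ref{sec:hom}.

\section{Context and definitions}\label{sec:def}

The letters $c,C$ denote positive absolute constants, and $\asymp$ is equality up to such constants. We write $a\lesssim a'$, or $a=\tO(a')$, for $|a|\le C(\log N)^Ca'$. None of these constants depends on $C_0$, which is chosen last. Thus a quantity $\lesssim L^{-1/2}$ is as small as we wish. Also $L\le N^3$.

An event is \emph{overwhelming} if its complement has probability at most $e^{-c\log^4N}$. A quantity is \emph{negligible} if it is at most $e^{-c\log^2N}$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. Gradients and divergences refer to the underlying real spaces, and $dx$ is the uniform probability on $\PP^n$.

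\begin{definition}\label{defs}
Let $x$ be a unit vector and $\tau>0$.
\begin{enumerate}
\item The \emph{jets} of $f$ at $x$ are
\[
b=f(x),\qquad J=\frac{Df(x)|_{x^\perp}}{\sqrt d},\qquad Q=\frac{D^2f(x)|_{x^\perp}}{\sqrt{d(d-1)}},
\]
and the higher ones, normalized in the same way. They are orthogonal coordinates on $\mathcal H$. For Gaussian $f$ they are independent, $b$ and $J$ have standard complex Gaussian entries, and $\E Q_{aij}\overline{Q_{a'i'j'}}=\delta_{aa'}(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'})$.

\item $\Xi\mapsto Q^*[\Xi]$ is the adjoint of $v\mapsto Q(v,\cdot)$. That is, $Q^*[\Xi]_i=\sum_{a,j}\Xi_{aj}\overline{Q_{aij}}$.

\item $s=|b|^2$, $R_\lambda=(JJ^*+\lambda^2)^{-1}$, $P_\lambda=\lambda^2R_\lambda$, and $T(\lambda)=\tr P_\lambda$. We let $T_0(\lambda)$ be the positive root of $T^2/\lambda^2+T=n$. When $\lambda$ is omitted, $\lambda=\tau$.

\item $k_\lambda=\lambda\sqrt n$, $k=k_\tau$, $\ell=\sqrt{k/n}$, $\sigma=L\tau$, and $\kappa=\sqrt{1-1/d}$. Note that $\tau=\ell\sqrt k$, and that $T_0(\lambda)\asymp k_\lambda$ for $\lambda\le3\sqrt n$.

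\item $H=\left(\begin{smallmatrix}0&J\\J^*&0\end{smallmatrix}\right)$ and $\Lambda_\lambda=(I+H^2/\lambda^2)^{1/4}$. For $w$ in the source or the target of $J$ we put $|w|_{\pm\lambda}=|\Lambda_\lambda^{\pm1}w|$. These two norms are dual, and $|w|_{+\lambda}$ decreases with $\lambda$.

\item $\Delta=\det(JJ^*+\tau^2)$. Its Gaussian mean is $Z=n!\sum_j\binom nj\tau^{2j}/j!$, so that $n!\le Z\le n!\,e^{2k}$.

\item We use three densities with respect to $dx$:
\[
\pi_\tau=\frac{\tau^2\Delta\,(1+b^*Rb)}{(s+\tau^2)^{n+1}},\qquad
m=\frac{e^s\Delta}{s^nZ},\qquad
\pi_{\beta,\tau}=\Bigl(\frac s{\beta^2}\Bigr)^ne^{-s/\beta^2}m .
\]
If $\pi_{\beta,\tau}\,dx$ is averaged over $f$, the jets get a probability law $\mathbf P_{\beta,\tau}$. Under it they are independent, $b/\beta$ is standard Gaussian, $J$ has density $\Delta/Z$ with respect to the Gaussian law, and the others are unchanged.

\item Let $q=\lceil\log_2n\rceil$, $\lambda_0=\tau$, and $\lambda_j^2=\tau^2+4^j/n$ for $1\le j\le q$. Put
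\[
p_j=\frac{P_{\lambda_j}b}{b^*P_{\lambda_j}b},\qquad p_{q+1}=\frac bs,\qquad p=p_0,\qquad
\mathcal C=\sum_{j=0}^q(p_jp_{j+1}^*-p_{j+1}p_j^*),
\]
\[
\Omega(r)=rp^*-pr^*+i\im(r^*b)\,pp^*+\re(r^*b)\,\mathcal C .
\]
Both $\mathcal C$ and $\Omega(r)$ are skew-Hermitian. Since $p_j^*b=1$,
\begin{equation}\label{eq:rot}
\mathcal Cb=p-b/s,\qquad \Omega(r)b=r-\re(r^*b)\,b/s .
\end{equation}

\item With $a_1=1-\frac sn(1+\tr R)$, $c_\tau=\tau/\sqrt{\tau^2+4n}$ and $a_2=\frac sn-c_\tau$, let
\[
\Xi_0=a_1(b^*Pb)\,\mathcal CJ-a_2RJ,\qquad \mathcal A(v)=\Omega(Jv)J+bv^* .
\]

\item Let $\Gamma=(I+J^*J/\sigma^2)^{-2}$. For $\gamma\in\C\setminus\{0\}$, consider the real-linear operators $\mathcal Kz=Q^*[\mathcal A(\Gamma z/\gamma)]$ and $S=(I-\mathcal K)^{-1}$. Let $S_1$ be the complex-linear part of $S$. We take for $\gamma$ the limit of the iteration $\gamma\mapsto\kappa\tr(\Gamma S_1)$, started at $\kappa\tr\Gamma$. The \emph{corrector} is
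\[
v_1=\Gamma S\,Q^*[\Xi_0]/\gamma .
\]
Writing $r=Jv_1$ and $\Xi=\Xi_0+\mathcal A(v_1)$, we have
\begin{equation}\label{eq:fix}
v_1=\Gamma Q^*[\Xi]/\gamma,\qquad \gamma=\kappa\tr(\Gamma S_1).
\end{equation}

\item $v=v_0+v_1$ and $\varrho=-\re(b^*Jv)/s$. Step 3 is the flow $\sqrt d\,\dot x=v$, $\dot\tau=-\varrho\tau$.
\end{enumerate}
\end{definition}

All these definitions commute with unitary changes of basis in the source and in the target of $J$. In particular $v$ is a vector field on $\PP^n$, wherever it is defined.

We shall use three standard facts. First, by the Cauchy--Binet formula $\Delta$ is a positive combination of squared moduli of minors. A Gaussian minor of size $j$ has second moment $j!$ and fourth moment $j!(j+1)!$. Hence $\Delta/Z$ has $L^2$ norm at most $\sqrt{n+1}$. So overwhelming and negligible events remain so when the Gaussian law of $J$ is weighted by $\Delta/Z$, or by $|\det J|^2/n!$.

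Second, with overwhelming probability,
\begin{equation}\label{eq:sup}
|f(z)|\lesssim\sqrt n\,|z|^d\qquad\text{for all }z\in\C^{n+1}.
\end{equation}
This follows from a net of mesh $1/(2d)$ in the sphere and Bernstein's inequality. It also holds under $\mathbf P_{\beta,\tau}$ when $\beta\le1$. By Cauchy's estimate, the map $y\mapsto f(x+y/\sqrt d)$ on $x^\perp$ and its first three derivatives then have norms $\lesssim\sqrt n$ for $|y|\le1$.

Third, let $\xi$ be a standard complex Gaussian vector, and let $\delta\Phi=\dv\Phi-2\re\langle\xi,\Phi\rangle$ be the Gaussian divergence of a vector field $\Phi$. Meyer's inequality \cite[Section 1.5]{Nu} states that, in any dimension and for $p\ge2$,
\begin{equation}\label{eq:meyer}
\|\delta\Phi\|_{L^p}\le p^C\bigl\|\,|\Phi|+\|\nabla\Phi\|_F\bigr\|_{L^p}.
\end{equation}
The constant is polynomial in $p$ because the norms of the Gaussian Riesz transform in $L^p$ and in its dual are \cite{Pi,LC}.

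\begin{lemma}\label{meyer}
Let $\omega$ be a random parameter independent of $\xi$, and let $A$ be an overwhelming set of pairs $(\xi,\omega)$. Suppose $\Phi$ is smooth on the $N^{-C}$-neighborhood of $A$, and $|\Phi|+\|\nabla_\xi\Phi\|_F\le a$ there. Then $|\delta\Phi|\lesssim a$ outside an event of negligible probability.
\end{lemma}

\begin{proof}
Multiply $\Phi$ by a $2N^C$-Lipschitz cutoff equal to $1$ near $A$. Apply \eqref{eq:meyer} with $p=\log^2N$, and then Markov's inequality. The gradient of the cutoff contributes at most $2N^Ca\,\mathrm{Prob}(A^c)^{1/p}\le a$.
\end{proof}

\section{Variation of the vector field}\label{sec:var}

In this section and the next we assume
\begin{equation}\label{eq:range}
n\ge L^7,\qquad L\le k\le n/L^4,\qquad \beta\asymp L^2k/n .
\end{equation}
Then $n\beta^2\le Ck$ and $\tau^2/(\beta k)\asymp L^{-2}$.

Fix a triple $(b,J,Q)$, and put $Y_1=\beta^2k\,\mathcal CJ$ and $Y_2=\ell^2RJ$. We measure perturbations $b',J',Q'$ in norms attached to this triple, where $\lambda$ ranges over $[\tau,3\sqrt n]$:
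\begin{align*}
\|b'\|_\circ&=\inf\bigl\{|c|+|w|/(\beta\sqrt k):\ b'=cb+w\bigr\},\\
\|J'\|_\circ&=\sup_\lambda\ k_\lambda^{-1/2}\sup\bigl\{|J'w|_{-\lambda}:\ |w|_{+\lambda}\le1\bigr\}.
\end{align*}
The norm $\|Q'\|_\circ$ is the least $a$ such that, for all $w,w',\lambda$ and for $i=1,2$,
\begin{align}
|Q'(w,w')|_{-\lambda}&\le a\sqrt{k_\lambda}\,|w|_{+\lambda}|w'|_{+\lambda},\label{eq:Q1}\\
|b^*Q'(w,w')|&\le a\sqrt{k_\sigma}\,|b|\,|w|_{+\sigma}|w'|_{+\sigma},\label{eq:Q2}\\
|Q'^*[Y_i]|_{-\sigma}&\le a\sqrt{k_\sigma}\,\tau .\label{eq:Q3}
\end{align}
The triple is \emph{good} if, for all such $\lambda$,
\begin{gather*}
\|J\|\le C\sqrt n,\qquad |T(\lambda)-T_0(\lambda)|\lesssim1,\qquad \|Q\|_\circ\lesssim1,\\
s\asymp n\beta^2,\qquad b^*P_\lambda b\asymp\beta^2k_\lambda,\qquad |b|_{-\lambda}\lesssim\beta\sqrt{k_\lambda}.
\end{gather*}

Regard $(b,J,Q,\tau)$ as a point of a real vector space. Let $\mathcal B$ be the ball around it, in the complexification of this space, given by
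\[
\|b'\|_\circ+\|J'\|_\circ/\ell+\|Q'\|_\circ+|\tau'|/\tau<\epsilon ,
\]
where $1/\epsilon$ is a sufficiently large fixed power of $\log N$. A function is \emph{of order $a$} if it extends holomorphically to $\mathcal B$ with norm $\lesssim a$. The norms are always those attached to the center, and we may halve $\epsilon$ a bounded number of times. Bounded real-multilinear operations multiply orders.

\begin{theorem}\label{var}
The good triples are overwhelming, both under $\mathbf P_{\beta,\tau}$ and without the weight $\Delta/Z$. At a good triple the iteration defining $\gamma$ converges geometrically on $\mathcal B$, and the orders are as follows.
\[
\begin{array}{c|cccccc}
\text{function}&v_0&v_1&r&\Xi&\gamma^{\pm1}&\varrho-1\\ \hline
\text{norm}&|\cdot|_{+\tau}&|\cdot|_{+\sigma}&|\cdot|_{+\sigma}&\|\cdot\|_F&|\cdot|&|\cdot|\\
\text{order}&L^2\ell&\ell/\sqrt L&\sigma\ell/\sqrt L&\tau&k_\sigma^{\pm1}&k/n
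\end{array}
\]
The operator $S$ is of order $1$ for $|\cdot|_{-\sigma}$. If $\gamma$ is treated as a free variable, then $\gamma\nabla_\gamma v_1$ and $\gamma\nabla_\gamma r$ have the orders of $v_1$ and $r$.
\end{theorem}

\begin{corollary}\label{cauchy}
Let $\Phi$ take values in a Euclidean space and be of order $a$. In Frobenius norm, $\nabla_J\Phi$ is of order $a/\ell$ and $\nabla_Q\Phi$ is of order $a$. The derivatives $\tau\partial_\tau\Phi$ and $\partial_b\Phi[b]$ are of order $a$.
\end{corollary}

We prove both statements after four lemmas.

\begin{lemma}\label{rigid}
For any $n$ and Gaussian $J$, with overwhelming probability, $|T(\lambda)-T_0(\lambda)|\lesssim1$ for all $n^{-1/2}\le\lambda\le3\sqrt n$. Then $J$ has $\lesssim k_\lambda$ singular values below $\lambda$, and $\|\Lambda_\lambda^{-1}\|_F^2\lesssim k_\lambda$.
\end{lemma}

\begin{proof}
The derivative of $R_\lambda J$ in the direction $J'$ is
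\[
R_\lambda J'(I+J^*J/\lambda^2)^{-1}-R_\lambda JJ'^*R_\lambda J .
\]
Hence $\|\nabla(R_\lambda J)\|_F\le C\tr R_\lambda$ and
\begin{equation}\label{eq:loop}
\delta(R_\lambda J)=2\bigl(T(\lambda)^2/\lambda^2+T(\lambda)-n\bigr).
\end{equation}
The right side has modulus at least $2|T^2-T_0^2|/\lambda^2$. Moreover $\|R_\lambda J\|_F\le1+\tr R_\lambda$ and $\lambda^2\le CT_0$. By \eqref{eq:meyer}, $X=\|T-T_0\|_{L^p}$ satisfies $\max(X^2,T_0X)\le p^C(X+T_0)$. So $X\le2p^C$.

Take $p=\log^4N$ and a union bound over a grid of mesh $N^{-C}$ in $\lambda$. At most $2T(\lambda)$ singular values lie below $\lambda$. The last assertion follows by summing over dyadic ranges.
\end{proof}

At a good triple we also have $\tr\Gamma\asymp k_\sigma$. Indeed $\tr\Gamma\le T(\sigma)$. The singular values above $A\sigma$ contribute at most $2T(A\sigma)/A^2\le Ck_\sigma/A$ to $T(\sigma)$. So, for a large absolute constant $A$, at least $ck_\sigma$ of them lie below $A\sigma$.

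\begin{lemma}\label{resolv}
Suppose $b$ and $J$ satisfy the conditions for a good triple. Let $\lambda$ be $\sigma$ or one of the $\lambda_j$.
\begin{enumerate}
\item Every fixed polynomial without constant term in $\lambda(H\pm i\lambda)^{-1}$ is of order $1$ as an operator from $|\cdot|_{-\lambda}$ to $|\cdot|_{+\lambda}$.
\item The vectors $p_j$ and $J^*p_j/\lambda_j$ are of order $1/(\beta\sqrt{k_{\lambda_j}})$ for $|\cdot|_{+\lambda_j}$. Apart from a scalar factor common to all $j$, they vary on $\mathcal B$ by at most $\tO(\epsilon\sqrt{k/k_{\lambda_j}})$ times this order. The same holds for $p_{q+1}$, with the scale $\lambda_q$.
\item $\|Y_1\|_1+\|Y_2\|_1\lesssim\tau$, and $\Omega(w)$ is of order $|w|_{+\sigma}\sqrt{k_\sigma}/(\beta k)$ in operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
At the center, $\lambda(H\pm i\lambda)^{-1}$ is an isometry between the two norms. From $|\cdot|_{+\lambda}$ to $|\cdot|_{-\lambda}$, the perturbation of $H$ has norm at most $C\epsilon\ell\sqrt{k_\lambda}=C\epsilon\lambda\sqrt{k/k_\lambda}$. The change of $\lambda_j$ is at most $C\epsilon\tau$, which satisfies the same bound. The change of $\sigma$ is at most $\epsilon\sigma$. A Neumann series gives (1), with relative variation $C\epsilon\sqrt{k/k_\lambda}$ when $\lambda=\lambda_j$.

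The operators $P_\lambda$ and $J^*P_\lambda/\lambda$ are blocks of such polynomials. Write the perturbed residual as a scalar times $b+w$, with $|w|\le C\epsilon\beta\sqrt k$. The bounds $|b|_{-\lambda}\lesssim\beta\sqrt{k_\lambda}$ and $b^*P_\lambda b\asymp\beta^2k_\lambda$ now give (2). At the scale $\lambda_q\asymp\sqrt n$ the norms are equivalent to the Euclidean one, which covers $p_{q+1}$.

Consecutive $\lambda_j$ have bounded ratios. So each term of $\mathcal CJ$ has trace norm $\lesssim\lambda/(\beta^2k_\lambda)=\tau/(\beta^2k)$. Also $\|RJ\|_1\le\|\Lambda_\tau^{-1}\|_F^2/\tau\lesssim\sqrt n$. Finally $w^*b$ is of order $\beta\sqrt{k_\sigma}|w|_{+\sigma}$, while $pp^*$ and $\mathcal C$ are of order $1/(\beta^2k)$. This proves (3).
\end{proof}

\begin{lemma}\label{gauss}
Let $b,J$ be as in Lemma \ref{resolv}, and let $J',Q'$ be independent Gaussian jets. Then $\|J'\|_\circ+\|Q'\|_\circ\lesssim1$, in mean square and with overwhelming probability. For arbitrary $J',Q'$ we have
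\[
\|J'\|_\circ\le\|J'\|/\sqrt k,\qquad \|Q'\|_\circ\lesssim\|Q'\|/\sqrt k,\qquad
\|\Lambda_\tau^{-1}J'\Lambda_\tau^{-1}\|_F\lesssim k\|J'\|_\circ .
\]
\end{lemma}

\begin{proof}
By the Sudakov--Fernique inequality, a Gaussian bilinear or trilinear form of bounded covariance has expected supremum at most $C\|\Lambda_\lambda^{-1}\|_F\lesssim\sqrt{k_\lambda}$ on the unit ball of $|\cdot|_{+\lambda}$. This handles $J'$, \eqref{eq:Q1} and \eqref{eq:Q2}, for which dyadic values of $\lambda$ suffice. For \eqref{eq:Q3}, the Gaussian vector $Q'^*[Y_i]$ has covariance at most $2\|Y_i\|_F^2$. Gaussian concentration gives the tails.

The first two deterministic bounds follow from the definitions and from $\|Y_i\|_1\lesssim\tau$. For the third, cut $J'$ into blocks along dyadic ranges of singular values of $J$, the lowest range being $[0,\tau]$. A block with scales $\lambda\le\lambda'$ has rank $\lesssim k_\lambda$ and norm at most $C\sqrt{k_{\lambda'}}\|J'\|_\circ$. It carries the weight $\tau/\sqrt{\lambda\lambda'}$, so it contributes $\lesssim k\|J'\|_\circ$.
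\end{proof}

\begin{lemma}\label{source}
At a good triple, $Q^*[\Xi_0]$ is of order $\sqrt{k_\sigma}\,\tau$ for $|\cdot|_{-\sigma}$. If $\gamma\asymp k_\sigma$ is a free variable, then $\mathcal K$ is of order $L^{-1/2}$ as an operator for $|\cdot|_{-\sigma}$.
\end{lemma}

\begin{proof}
The scalars $a_1$, $b^*Pb/(\beta^2k)$ and $a_2/\ell^2$ are of order $1$, since $s\le Ck$. So for the first assertion it is enough to treat $Y_1$ and $Y_2$. Their central values are covered by \eqref{eq:Q3}. We bound their variations by pairing them with $Q(w,\cdot)$, where $|w|_{+\sigma}=1$.

Remove the common scalar factor from $Y_1$. Its term at scale $\lambda$ then varies by matrices of rank one, whose factors have $|\cdot|_{+\lambda}$-norms with product $\lesssim\tau\sqrt{k/k_\lambda}$. By \eqref{eq:Q1} at the scale $\max(\lambda,\sigma)$, the pairing is
\[
\lesssim\sqrt{\max(k_\lambda,k_\sigma)}\;\tau\sqrt{k/k_\lambda}\le\sqrt{k_\sigma}\,\tau .
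\]

The matrix $RJ$ is a block of $(H-i\tau)^{-1}$. It therefore varies by a block of a product of two resolvents with a perturbation $E$ between them. Here $\|\Lambda_\tau^{-1}E\Lambda_\tau^{-1}\|_F\lesssim k\ell$, by Lemma \ref{gauss} for the change of $J$ and by $\tau\|\Lambda_\tau^{-2}\|_F\lesssim\tau\sqrt k$ for the change of $\tau$. Since $|w|_{+\tau}\le\sqrt L$, we also have $\|Q(w,\cdot)\|_\circ\lesssim\sqrt L$. The pairing with the variation of $Y_2$ is thus
\[
\lesssim\ell^2\,\tau^{-2}\,(k\ell)\,(k\sqrt L)=\sqrt{k_\sigma}\,\tau .
\]

Now let $|z|_{-\sigma}=1$ and $w=\Gamma z/\gamma$. By Lemma \ref{resolv}(1), the vectors $w$, $Jw/\sigma$ and $J^*Jw/\sigma^2$ are of order $1/k_\sigma$ for $|\cdot|_{+\sigma}$. We apply $Q^*$ to the terms of $\mathcal A(w)$.

By \eqref{eq:Q1}, the terms $(Jw)(J^*p)^*$ and $p\,(J^*Jw)^*$ contribute
\[
\sqrt{k_\sigma}\,\frac{\sigma^2}{k_\sigma\beta\sqrt k}=L^{3/2}\frac{\tau^2}{\beta k}\asymp L^{-1/2}.
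\]
The scalar $(Jw)^*b$ is of order $\sigma\beta/\sqrt{k_\sigma}$. It multiplies $Q^*[pp^*J]$ and $Q^*[\mathcal CJ]$, which are of order $\sqrt{k_\sigma}\,\tau/(\beta^2k)$. This contributes $\sigma\tau/(\beta k)\asymp L^{-1}$.

The term $bw^*$ contributes $|b|/\sqrt{k_\sigma}\le CL^{-1/2}$, by \eqref{eq:Q2}. That inequality persists on $\mathcal B$. Indeed the part of $b'$ not proportional to $b$ has norm at most $\beta\sqrt k$, and $\|Q\|\lesssim\sqrt n$ by \eqref{eq:Q1}.
\end{proof}

\subsection{Proof of Theorem \ref{var}}
The conditions on $J$ follow from Lemma \ref{rigid}. Those on $b$ follow from concentration of Gaussian quadratic forms, because $k_\lambda\ge L$. The condition on $Q$ is Lemma \ref{gauss}.

Let $\gamma$ range over the complexified ball of radius $\kappa\tr\Gamma/10$ around the central value of $\kappa\tr\Gamma$. By Lemma \ref{source}, $S-I$ is of order $L^{-1/2}$. An operator from $|\cdot|_{-\sigma}$ to $|\cdot|_{+\sigma}$ has trace at most its norm times $\|\Lambda_\sigma^{-1}\|_F^2$. So on $\mathcal B$ the function $\kappa\tr(\Gamma S_1)$ differs from the central value of $\kappa\tr\Gamma$ by $\tO(\epsilon+L^{-1/2})k_\sigma$.

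The iteration therefore maps the ball holomorphically into a much smaller concentric one. It is a contraction there, and its fixed point is holomorphic on $\mathcal B$.

Lemmas \ref{resolv} and \ref{source} give $v_1$ the order $\sqrt{k_\sigma}\,\tau/k_\sigma=\ell/\sqrt L$, and they give the orders of $v_0$ and $r$. The estimates in the proof of Lemma \ref{source}, without $Q^*$, show that $\Xi$ is of order $\tau$. Since $Jv_0=-b+Pb$,
\[
\varrho-1=-\frac{b^*Pb+\re(b^*r)}s .
\]
Here $b^*Pb$ is of order $\beta^2k$, and $b^*r$ is of order $\beta\sigma\tau\le\beta^2k$. The assertion on $\nabla_\gamma$ is Cauchy's estimate. \qed

\subsection{Proof of Corollary \ref{cauchy}}
For a Gaussian $J'$, the quantity $\|\nabla_J\Phi\|_F^2$ is a constant multiple of $\E|\partial_J\Phi[J']|^2$. By Cauchy's estimate, $|\partial_J\Phi[J']|\lesssim a\|J'\|_\circ/\ell$. Now use Lemma \ref{gauss}. The other derivatives are treated in the same way. \qed

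\section{Divergence of the vector field}\label{sec:div}

We write $\dv V$ for the divergence on $\PP^n$ of the flow $\sqrt d\,\dot x=V$. With respect to $m\,dx\,d\log\tau$, the flow of step 3 has divergence
\[
\mathcal E=m^{-1}\dv(mv)-m^{-1}\tau\partial_\tau(m\varrho).
\]

\begin{theorem}\label{div}
Under \eqref{eq:range}, $|\mathcal E|\lesssim L^{-1/2}$ outside an event of negligible $\mathbf P_{\beta,\tau}$-probability.
\end{theorem}

Move $x$ along a great circle with velocity $w/\sqrt d$, where $w\perp x$, and transport the basis of $x^\perp$ by the corresponding rotation. By Euler's identity,
\begin{equation}\label{eq:motion}
\dot b=Jw,\qquad \dot J=\kappa\,Q(w,\cdot)-bw^* .
\end{equation}
The motion of all the jets is skew-adjoint, since it comes from a unitary change of variables, and it couples only consecutive jets. The divergence of $V$ is $\sum_e\re\langle e,\dot V\rangle$, where $w=e$ runs through a real orthonormal basis of $x^\perp$.

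\begin{lemma}\label{piola}
$\dv(\Delta v_0)=2\Delta\bigl(T-n+b^*Pb\,\tr R+|v_0|^2\bigr)$.
\end{lemma}

\begin{proof}
Let $\partial_i$ be the holomorphic derivative along the $i$th vector $e_i$ of a complex orthonormal basis. By \eqref{eq:motion}, $\partial_ib=Je_i$, $\partial_iJ=\kappa Q(e_i,\cdot)$ and $\partial_iJ^*=-e_ib^*$. With $\widetilde R=(J^*J+\tau^2)^{-1}$ we have $v_0=-\widetilde RJ^*b$, and
\begin{align*}
\partial_iv_0&=-\widetilde RJ^*Je_i-\kappa\widetilde RJ^*Q(e_i,v_0)+(b^*Pb)\,\widetilde Re_i,\\
\partial_i\log\Delta&=\kappa\tr\bigl(\widetilde RJ^*Q(e_i,\cdot)\bigr)+v_0^*e_i .
\end{align*}
In $\sum_i\partial_i(\Delta v_0^i)$ the terms containing $Q$ cancel, because $Q$ is symmetric. The real divergence is twice the real part of this sum.
\end{proof}

\begin{corollary}\label{moser}
For every $f$, $n$ and $\tau$, the flow of step 2 transports the densities $\pi_\tau$ into each other.
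\end{corollary}

\begin{proof}
Put $a=1+b^*Rb$. We use $b^*Jv_0=\tau^2b^*Rb-s$ and $|v_0|^2=b^*Rb-\tau^2b^*R^2b$. Then $\dv(\pi_\tau v_0/a)$ and $\tau\partial_\tau\pi_\tau$ are both equal to
\[
\frac{2\pi_\tau}a\Bigl(1+|v_0|^2+aT-\frac{(n+1)\tau^2a}{s+\tau^2}\Bigr).
\]
This is the continuity equation.
\end{proof}

From now on $\delta_b,\delta_J,\delta_Q$ are the partial divergences, in the space of jets, with respect to $m$ times the Gaussian measure. Thus $\delta_b$ refers to the measure $s^{-n}db$, and $\delta_Q$ is the Gaussian divergence. For $J$ we have $\delta_J\Phi=\delta\Phi+2\re\langle RJ,\Phi\rangle$.

\begin{lemma}\label{rotation}
Let $\Omega(b,J,Q)$ be skew-Hermitian, with $\Omega(Ub,UJ,UQ)=U\Omega(b,J,Q) U^*$ for every unitary $U$. Then
\[
\delta_b(\Omega b)+\delta_J(\Omega J)+\delta_Q(\Omega Q)=0 .
\]
\end{lemma}

\begin{proof}
The flow of $(\Omega b,\Omega J,\Omega Q)$ commutes with the unitary group and preserves each orbit. An invariant measure is determined by its image in the space of orbits. So the flow preserves every invariant measure.
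\end{proof}

The next lemma explains the choice of $\Xi_0$. The failure of $v_0$ to preserve volume can be made up by a motion of $J$ alone.

\begin{lemma}\label{base}
Outside an event of negligible probability,
\[
m^{-1}\dv(mv_0)-m^{-1}\tau\partial_\tau(m\varrho)=-\delta_J\Xi_0+\tO(L^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $\alpha=b^*Pb/s$. By \eqref{eq:loop}, $\delta_J(RJ)=2\Theta$ with
\[
\Theta=T^2/\tau^2+T-n+\|RJ\|_F^2 .
\]
The factor $e^ss^{-n}$ in $m$ adds $(n-s)(1-\alpha)$ to the bracket in Lemma \ref{piola}. Rearranging,
\[
\tfrac12m^{-1}\dv(mv_0)=a_1(T-n\alpha)+\frac sn\,\Theta+\Bigl(|v_0|^2-\frac sn\|RJ\|_F^2\Bigr).
\]
The last term is a centered quadratic form in $b$. It is $\lesssim\beta^2\|R\|_F\le C\beta^2\sqrt k/\tau^2\le Ck^{-1/2}$.

Next, $\tau\partial_\tau\log m=2(T-\overline T)$, where $\overline T$ is the mean of $T$ under $\mathbf P_{\beta,\tau}$. By Lemma \ref{rigid}, Theorem \ref{var} and Corollary \ref{cauchy},
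\[
m^{-1}\tau\partial_\tau(m\varrho)=2(T-\overline T)+\tO(k/n).
\]

The function $T$ is concave in $\tau^2$, with derivative $\|RJ\|_F^2$. Compare this derivative with difference quotients of step $\tau^2k^{-1/2}$. Lemma \ref{rigid} shows that $\|RJ\|_F^2$ is deterministic up to $\tO(\sqrt k/\tau^2)$. Since $1/c_\tau=2T_0/\tau^2+1$, expanding $\Theta$ around $T=T_0$ gives
\[
c_\tau\Theta=T-\text{const}+\tO(k^{-1/2}).
\]
Being a divergence, $\Theta$ has mean zero. So the constant may be taken to be $\overline T$.

The left side of the lemma is therefore $2a_1(T-n\alpha)+a_2\delta_J(RJ)+\tO(L^{-1/2})$. Finally, by \eqref{eq:rot}, $(b^*Pb)\mathcal Cb=Pb-\alpha b$. This field is tangent to the spheres $s=\text{const}$, and its divergence $\delta_b$ is $2(T-n\alpha)$. Lemma \ref{rotation}, applied to $a_1(b^*Pb)\mathcal C$, which does not depend on $Q$, gives
\[
2a_1(T-n\alpha)=-\delta_J\bigl(a_1(b^*Pb)\mathcal CJ\bigr).\qedhere
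\]
\end{proof}

\begin{lemma}\label{ibp}
Let $Q'$ be an independent Gaussian jet, and put
\[
\widehat\Xi=\kappa\,\E_{Q'}\,Q'\bigl(\partial_Qv_1[Q'],\cdot\bigr).
\]
Outside an event of negligible probability,
\[
m^{-1}\dv(mv_1)=\delta_br+\delta_J(\widehat\Xi-bv_1^*)+\tO(L^{-1/2}).
\]
\end{lemma}

\begin{proof}
Put $V=mv_1$. We split $\dv V$ according to the pairs of consecutive jets.

By \eqref{eq:motion}, the pair $(b,J)$ gives $\dv_b(JV)-\dv_J(bV^*)$. This equals $m\delta_br-m\delta_J(bv_1^*)$, because $\re\langle b,JV\rangle=\re\langle J,bV^*\rangle$.

For the pair $(J,Q)$, write $\mathcal T_eQ=\kappa Q(e,\cdot)$. Its contribution is
\[
\sum_e\bigl(\re\langle\mathcal T_eQ,\nabla_JV^e\rangle-\re\langle\mathcal T_e^*J,\nabla_QV^e\rangle\bigr).
\]
Put $\mathcal U=\frac1{2m}\sum_e\mathcal T_e^*\nabla_JV^e$, and note that $m\widehat\Xi=\frac12\sum_e\mathcal T_e\nabla_QV^e$. The sum above equals $m\delta_J\widehat\Xi-m\delta_Q\mathcal U$. Indeed, when the two divergences are expanded, their mixed second derivatives cancel.

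We have $\sum_e\|\mathcal T_eQ\|_F^2\le C\|Q\|_F^2$. So $\mathcal U$ is the image, under a fixed linear map of bounded norm, of $\nabla_Jv_1+2v_1\otimes RJ$. The matrix $RJ$ is of order $1/\ell$ in Frobenius norm. By Theorem \ref{var} and Corollary \ref{cauchy}, both $\mathcal U$ and $\nabla_Q\mathcal U$ are of order $L^{-1/2}$. Lemma \ref{meyer} gives $|\delta_Q\mathcal U|\lesssim L^{-1/2}$.

The field $V$ does not depend on the third jet. So the remaining contribution is linear in that jet. After division by $m$ it is a Gaussian variable with standard deviation at most $C\|\nabla_Qv_1\|_F\lesssim\ell/\sqrt L$.
\end{proof}

\subsection{Proof of Theorem \ref{div}}
We first compute $\widehat\Xi$. Differentiating \eqref{eq:fix},
\begin{equation}\label{eq:dv1}
\partial_Qv_1[Q']=\Gamma S\,Q'^*[\Xi]/\gamma+\partial_\gamma v_1\bigl[\partial_Q\gamma[Q']\bigr].
\end{equation}
The covariance of $Q'$ shows that, for a complex-linear $A$,
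\[
\E\,Q'(A\,Q'^*[\Xi],\cdot)=(\tr A)\,\Xi+\Xi A .
\]
For an antilinear $A$ this expectation vanishes. By the choice of $\gamma$ we obtain $\widehat\Xi=\Xi+\Xi'$, where $\Xi'$ is the sum of $\kappa\,\Xi\Gamma S_1/\gamma$ and of the contribution of the last term of \eqref{eq:dv1}.

The first of these is of order $\tau/k_\sigma\le\ell/L$ in Frobenius norm. The second is bounded by $C\|\nabla_\gamma v_1\|\,\|\nabla_Q\gamma\|_F$, and so is of order $\ell/\sqrt L$. Hence $\nabla_J\Xi'$ is of order $L^{-1/2}$. Lemma \ref{meyer} and $\|RJ\|_F\lesssim1/\ell$ give $|\delta_J\Xi'|\lesssim L^{-1/2}$.

We have $\Xi-bv_1^*=\Xi_0+\Omega(r)J$. Adding Lemmas \ref{base} and \ref{ibp},
\[
\mathcal E=\delta_br+\delta_J(\Omega(r)J)+\tO(L^{-1/2}).
\]
By \eqref{eq:rot}, $r=\Omega(r)b+\varphi b$, where $\varphi=\re(r^*b)/s$ is of order $k/n$. The field $b$ preserves $s^{-n}db$. So $\delta_b(\varphi b)=\partial_b\varphi[b]\lesssim k/n$. Lemma \ref{rotation} now gives
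\[
\mathcal E=-\delta_Q(\Omega(r)Q)+\tO(L^{-1/2}).
\]

It remains to bound this last divergence. Write $\Omega(r)=\sum_wr^w\,\Omega(w)$, where $w$ runs through a real orthonormal basis of the target. Each $\Omega(w)$ is independent of $Q$ and acts skew-symmetrically on the space of $Q$. Therefore
\[
\delta_Q(\Omega(r)Q)=\re\langle\mathcal Y,Q\rangle,\qquad \mathcal Y=-\sum_w\Omega(w)\nabla_Qr^w .
\]
The Hessian of $r^w$ is symmetric, so $\dv_Q\mathcal Y=0$. Consequently $\re\langle\mathcal Y,Q\rangle=-\frac12\delta_Q\mathcal Y$.

Let $B=J\Gamma S/\gamma$. It is of order $\sigma/k_\sigma$ from $|\cdot|_{-\sigma}$ to $|\cdot|_{+\sigma}$. The first term of \eqref{eq:dv1} contributes to $\mathcal Y$ the linear form
\[
Q'\mapsto\sum_e\re\bigl\langle Q'(e,\cdot),\,\Omega(Be)^*\,\Xi\bigr\rangle .
\]
Its norm is at most $C\|\Xi\|_F\bigl(\sum_e\|\Omega(Be)\|^2\bigr)^{1/2}$. By Lemma \ref{resolv}(3) and $\sum_e|e|_{-\sigma}^2\lesssim k_\sigma$, it is of order
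\[
\tau\cdot\frac{\sqrt{k_\sigma}}{\beta k}\cdot\frac\sigma{k_\sigma}\cdot\sqrt{k_\sigma}=\frac{\sigma\tau}{\beta k}\asymp L^{-1}.
\]
The second term of \eqref{eq:dv1} contributes $\Omega(\partial_\gamma r)$ applied to $\nabla_Q\gamma$, for each of the two real coordinates of $\gamma$. This is of order $(\sigma\ell/\sqrt L)\sqrt{k_\sigma}/(\beta k)\asymp L^{-1}$.

So $\mathcal Y$ and $\nabla_Q\mathcal Y$ are of order $L^{-1}$, and Lemma \ref{meyer} ends the proof. \qed

\section{The homotopy}\label{sec:hom}

We complete the description of the algorithm and prove Theorem \ref{main}. In step 4 we draw a Gamma variable $g$ of shape $n+1$ and put
\begin{equation}\label{eq:beta}
u=\frac g{s\,\tau_1^2/\tau_2^2+\tau_1^2},\qquad \beta=\frac{\tau_2}{\tau_1\sqrt{1+u}} .
\end{equation}
The system $h$ is $h_0+(b/\beta-h_0(x))\langle\cdot,x\rangle^d$, with $h_0$ Gaussian. Let $G$ be the first jet of $h$ at $x$. If $n\ge L^7$, the weight of step 5 is
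\begin{equation}\label{eq:W}
W=e^{-s}\,\frac Z{n!}\,\frac{|\det(J-\beta G)|^2}\Delta ,
\end{equation}
computed with $\tau=\tau_2$. If $n<L^7$ it is
\begin{equation}\label{eq:Wsmall}
W=\mathbf 1_{n\le u\le2n}\,\Bigl(1+\frac1u\Bigr)^ne^{u/n-s}\,\frac{|\det(J-\beta G)|^2}{\Delta\,(1+b^*Rb)} .
\end{equation}

For measures $\nu,\nu'$ depending on $f$, we write $\nu\approx\nu'$ if $\nu$ is the sum of two measures of the following kinds. The first has density $1+\tO(L^{-1/2})$ with respect to $\nu'$. The second is signed, and its total variation has negligible mean over $f$.

\begin{lemma}\label{law}
Suppose steps 2 and 3 are performed exactly, and let $\nu$ be the law of $(x,\beta)$ given $f$. If $n\ge L^7$, then $\nu\approx\chi(d\beta)\,\pi_{\beta,\tau_2}\,dx$, where $\chi$ is a probability measure which does not depend on $f$ and is carried by $\beta\asymp L^3/n$. If $n<L^7$, the law of $(x,u)$ is $\approx$ the measure \eqref{eq:joint} below.
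\end{lemma}

\begin{proof}
On the event \eqref{eq:sup} we have $\pi_{\tau_0}=1+\tO(n^2/\tau_0^2)$. By Corollary \ref{moser}, the law of $x$ after step 2 is $\approx\pi_{\tau_1}dx$. Step 3 conserves $s/\tau^2$, so we may think of $u$ as drawn at the end of step 2. With $\tau=\tau_1$, the law of $(x,u)$ at that moment is $\approx$
\begin{equation}\label{eq:joint}
\frac{\tau^2}{n!}\,u^ne^{-u(s+\tau^2)}\,\Delta\,(1+b^*Rb)\,du\,dx .
\end{equation}
This settles the case $n<L^7$.

Let $n\ge L^7$ and $\beta_1=(1+u)^{-1/2}$. The density \eqref{eq:joint} is a function of $u$ times $(1+b^*Rb)\,\pi_{\beta_1,\tau_1}$. After averaging over $f$, the density of $u$ is proportional to $\exp(-n\log(1+1/u)-nu/L^8)$, up to a factor between $1$ and $N^C$. So $L^4/4\le u\le4L^4$ with overwhelming probability, and then \eqref{eq:range} holds for $(\beta_1,\tau_1)$.

Under $\mathbf P_{\beta_1,\tau_1}$ we have, with overwhelming probability,
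\[
b^*Rb=\beta_1^2\,T_0\,\tau_1^{-2}\,\bigl(1+\tO(k^{-1/2})\bigr).
\]
The factor $1+b^*Rb$ can therefore be absorbed into the law of $u$.

Fix $\beta_1$ in this range, and put $\pi^\tau=\pi_{\beta_1\tau/\tau_1,\tau}$. Condition \eqref{eq:range} holds for all $\tau\in[\tau_2,\tau_1]$. Choose a grid of mesh $N^{-C}$ in $\log\tau$. Call $(x,\tau)$ \emph{safe} if \eqref{eq:sup} holds, the triple is good, and $|\mathcal E|\lesssim L^{-1/2}$. Near a safe point, the jets and $\mathcal E$ are Lipschitz with a constant polynomial in $N$. So a trajectory which is safe at one grid value is defined up to the next, with $|\mathcal E|\lesssim L^{-1/2}$ on the way.

The flux of $m\,dx\,d\log\tau$ through a level of $\tau$ is $\varrho\,m\,dx$, with $\varrho=1+\tO(L^{-4})$. The ratio $\pi^\tau/m$ is constant along trajectories, and the total time is $O(\log n)$. By Liouville's formula, the flow carries $\pi^{\tau_1}$ to $(1+\tO(L^{-1/2}))\pi^\tau$ along the trajectories which have been safe at all earlier grid values.

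The mass lost at a grid value $\tau$ is thus at most twice the $\pi^\tau$-mass of the unsafe points. Its mean over $f$ is negligible, by Theorems \ref{var} and \ref{div}. The same argument for the backward flow shows that the part of $\pi^{\tau_2}$ not reached by safe trajectories has negligible mean.
\end{proof}

\begin{lemma}\label{taylor}
Steps 1 to 5 can be carried out with $NL^C$ operations, in such a way that Lemma \ref{law} remains true.
\end{lemma}

\begin{proof}
Work in the chart $y\mapsto x+y/\sqrt d$, $y\perp x$, and transport bases by the rotation in the plane of $x$ and $y$. The jets $b(y),J(y),Q(y)$ are polynomials in $y$, $\bar y$ and the derivatives of order at most two of $f(x+y/\sqrt d)$. Their coefficients are analytic functions of $|y|^2$, bounded uniformly in $d$. Under \eqref{eq:sup} the jets therefore extend to a complexified ball of radius $c$, with operator norms $\lesssim\sqrt n$. A velocity $w$ becomes
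\[
\dot y=(1+O(|y|^2))\,w+O(|y||w|)\,y,\qquad \dot b=Jw+O(|y||w|)\,b,
\]
where the $O$-terms are analytic scalars.

In step 2 we have $\tau\ge\sqrt n/L^7$. So the field is holomorphic and bounded by $L^C$ on a Euclidean ball of radius $L^{-C}$ in $(y,\log\tau)$.

In step 3 we take $\log\tau$ as the time and treat $b$ as an additional unknown. Center the chart at a safe point. By \eqref{eq:motion}, $J(y)-J$ is $\kappa Q(y,\cdot)-by^*$ plus a remainder of norm $\lesssim\sqrt n|y|^2$. Also $\|Q(y)-Q\|\lesssim\sqrt n|y|$. For $|y|_{+\tau}\le\ell$, Lemma \ref{gauss} gives
\[
\|J(y)-J\|_\circ/\ell+\|Q(y)-Q\|_\circ\lesssim|y|_{+\tau}/\ell .
\]
By Theorem \ref{var}, $\dot y$ is of order $L^2\ell$ for $|\cdot|_{+\tau}$. Moreover $Jv=-b+Pb+r$, where $Pb$ and $r$ are of order $\beta\sqrt k$. So $\dot b$ is of order $1$ for $\|\cdot\|_\circ$.

In both steps, Picard's theorem shows that the solution is holomorphic on a disc of radius $L^{-C}$ in time. It is $N^C$-Lipschitz in the initial condition, on a ball of radius $N^{-C}$. We advance by half that radius in time, using the Taylor polynomial of degree $j$ and $j$ iterations for $\gamma$. There are $L^C$ such advances. Each makes an error $N^C2^{-j}$ and multiplies earlier errors by at most $N^C$. With $j$ a large enough power of $L$, the final error is below $e^{-\log^4N}$ on every safe trajectory.

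The Taylor polynomial is computed by Picard iteration in truncated power series. This costs $j^C$ times one evaluation of the field. A monomial involves at most $1+\log_2N$ distinct variables, so the jets cost $\lesssim N$ operations. The matrix of $\mathcal K$ is formed from the contractions of $Q$ with $J^*p$, $p$, $b$ and a few fixed matrices. These and the remaining linear algebra cost $\lesssim n^3\le2N$ per iteration. A division by zero counts as a rejection.

Before step 4 we replace the computed point by a uniform point in the ball of radius $N^{-C}$ around it. This makes the effect of the numerical error negligible in total variation. It preserves the relation $\approx$, since under \eqref{eq:sup} the logarithms of the densities of $x$ in Lemma \ref{law} are Lipschitz with a constant polynomial in $N$.
\end{proof}

Given $f$, define a probability law $\iota$ on triples $(x,\beta,h)$ as follows. Draw $\beta$ according to $\chi$ if $n\ge L^7$, and with $\beta^{-2}-1$ uniform in $[n,2n]$ otherwise. Draw a Gaussian $h$, and let $x$ be uniform among the zeros of $f-\beta h$.

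\begin{lemma}\label{weight}
The law of the triple produced by steps 1 to 4, weighted by $W$, is $\iota$ up to the error in Lemma \ref{law}. More precisely, $W$ is the density of $\iota$ with respect to the measure of that lemma, completed by the law of $h$ in step 4. Moreover $\E\int W\,d\iota\le CL^2$.
\end{lemma}

\begin{proof}
The volume of $\PP^n$ is $\pi^n/n!$, and $f-\beta h$ has $d^n$ zeros. By the Kac--Rice formula, $(x,h)$ has density $\beta^{-2n}e^{-s/\beta^2}|\det(J-\beta G)|^2/n!$ with respect to $dx$ and the conditional law of step 4. Dividing by $\pi_{\beta,\tau_2}$, or by \eqref{eq:joint}, gives \eqref{eq:W} and \eqref{eq:Wsmall}.

The weight \eqref{eq:Wsmall} is at most $e^3$ times the expression \eqref{eq:W}. In both cases $n\beta^2\le1$, $\tau\le1$ and $1\le k\le L$. It is therefore enough to bound
\[
X=\frac Z{n!^2}\,\E\,\frac{|\det(J-\beta G)|^4}\Delta ,
\]
where $J$ and $G$ are independent and Gaussian.

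Write $J-\beta G=\sqrt{1+\beta^2}\,J'$. Then $J=(J'+\beta G')/\sqrt{1+\beta^2}$, with $J'$ and $G'$ independent and Gaussian. We use
\[
\Delta^{-1}=\pi^{-n}\int_{\C^n}e^{-\tau^2|y|^2-|J^*y|^2}\,dy .
\]
The weight $|\det J'|^4$ has mass $n!(n+1)!$. Under it, $|J'^*y|^2/|y|^2$ is a Gamma variable of shape $n+2$. Averaging $e^{-|J^*y|^2}$ first over $G'$ and then over $J'$ gives at most $(1+\beta^2t)^2(1+t)^{-n-2}$, where $t=|y|^2$. Hence
\[
X\le(1+\beta^2)^{2n}e^{2k}\,n(n+1)\int_0^\infty\frac{t^{n-1}(1+\beta^2t)^2}{(1+t)^{n+2}}\,e^{-\tau^2t}\,dt .
\]
The substitution $w=n/(1+t)$ yields
\[
X\le Ce^{2k}\int_0^\infty(w+1/w)\,e^{-w-k^2/w}\,dw\le Ck^2.\qedhere
\]
\end{proof}

In step 6, let $J$ be the first jet of $f-th$ at its current zero, and put
\[
\tilde\mu=1+\|J^{-1}\|_F/\sqrt n .
\]
We decrease $t$ by $1/(Ln\tilde\mu^2)$, or to $0$ if that is closer. We then perform $\lceil\log_2N\rceil$ Newton iterations in the chart centered at the current point.

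\begin{lemma}\label{newton}
Let $(x,\beta,h)$ have law $\iota$. The zero of $f$ at the end of the path is uniformly distributed. Outside an event of negligible probability, step 6 follows this path correctly, and its result passes the test of step 7 if the limit on the number of steps is not reached. The number of steps needed is then bounded by a variable of mean at most $L^6$.
\end{lemma}

\begin{proof}
Almost surely the segment $f-th$, $0\le t\le\beta$, avoids the discriminant. So continuation is a bijection between sets of zeros, and for every $t$ the current zero $\zeta_t$ is uniform among those of the Gaussian system $f-th$.

Up to the scale $\sqrt{1+t^2}$, the jet $J$ at $\zeta_t$ has Gaussian law weighted by $|\det J|^2/n!$. The jet $Q$ and the vector $h(\zeta_t)$ are Gaussian and independent of $J$. Under this weight Cramer's rule gives $\E\|J^{-1}\|_F^2=n$, so $\E\tilde\mu^2\le4$.

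Use the norms $|\cdot|_\pm$ of the scale $\lambda=n^{-1/2}$. By Lemma \ref{rigid} and the proof of Lemma \ref{gauss}, for each $t$ we have with overwhelming probability
\begin{equation}\label{eq:last}
\|\Lambda_\lambda^{-1}\|_F\lesssim1,\qquad |h(\zeta_t)|_-\lesssim1,\qquad |Q(w,w')|_-\lesssim|w|_+|w'|_+ .
\end{equation}
Assume \eqref{eq:sup} for $f$ and $h$. The three quantities bounded in \eqref{eq:last} then change at a rate at most $N^C\tilde\mu$. If \eqref{eq:last} holds at $t=0$ and fails by a factor $2$ later, the integral of $N^C\tilde\mu$ over the times at which it fails is at least $1$. By the Cauchy--Schwarz inequality this has negligible probability. So we may assume \eqref{eq:last} for all $t$.

In the chart at $\zeta_t$, the second derivative from $|\cdot|_+$ to $|\cdot|_-$ remains $\lesssim1$ for $|y|\le n^{-1/2}$ and $|t'-t|\le1/n$, by \eqref{eq:sup}. From $|\cdot|_-$ to $|\cdot|_+$, the inverse $J^{-1}$ has norm at most $\sqrt n\,\tilde\mu$.

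Let $|t'-t|\le1/(Ln\tilde\mu^2)$. The derivative changes by $\lesssim\sqrt n\,|t'-t|$, so the norm of its inverse at most doubles. The first Newton correction is $\lesssim1/(L\sqrt n\,\tilde\mu)$. The product of these two bounds with the second derivative is $\lesssim1/L$.

Kantorovich's theorem shows that Newton's method converges to $\zeta_{t'}$. After our iterations the error is at most $2^{-N}/\tilde\mu$. This is harmless for the next step, and it is small enough for the final test.

Over the step, the inverse changes by $\lesssim\sqrt n\,\tilde\mu/L$ from $|\cdot|_-$ to $|\cdot|_+$. The same bound holds in Frobenius norm, by the first inequality of \eqref{eq:last}. So $\tilde\mu$ changes by a factor at most $2$. The number of steps is at most $1+CLn\int_0^\beta\tilde\mu^2\,dt$, and $n\beta\le CL^{7/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The test of \cite[Theorem 4.1]{DMS} certifies $x$ as an approximate zero when
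\[
\tfrac12d^{3/2}\,\mu(f,x)\,\bigl|Df(x)|_{x^\perp}^{-1}f(x)\bigr|\le0.049,
\]
where $|x|=1$ and $\mu$ is the condition number. We bound the operator norm in $\mu$ by the Frobenius norm. The algorithm of \cite{BP} stops almost surely and also returns an approximate zero. This proves assertion 1.

At most $N^C$ triples are proposed in all, so the negligible errors of Lemmas \ref{law} and \ref{taylor} remain negligible. Up to these errors, a proposal made with the parameter $M$ is accepted according to the measure
\begin{equation}\label{eq:acc}
\frac{1+\tO(L^{-1/2})}M\,\min(1,M/W)\,\iota .
\end{equation}
By Lemma \ref{weight}, the function $\theta_M(f)=\iota(W>M)$ has mean at most $CL^2/M$. If $\theta_M(f)\le1/2$, the probability that all $\lceil M\log^2N\rceil$ proposals are rejected is negligible. So the loop passes beyond the value $M$ with probability at most $CL^2/M$, plus a negligible term. Summing over the $O(\log N)$ values of $M$, the expected number of proposals is $\lesssim L^3$. Each costs $NL^C$ operations.

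By \eqref{eq:acc}, the law of the accepted triple is at most $C\log^3N$ times $\iota$, up to a negligible error. Lemma \ref{newton} shows that step 6 makes $\lesssim L^6$ steps on average, each of cost $\lesssim N$. By Markov's inequality, the algorithm of \cite{BP} is called with probability $\lesssim L^6N^{-C_1}$.

The mean running time of that algorithm on the input $f$ has second moment at most $N^C$. This is the variance bound of Beltr\'an and Shub \cite{BSv} for the mean condition length, applied to the reversed paths. By the Cauchy--Schwarz inequality, its contribution to the expected cost is at most $1$ when $C_1$ is large. This proves assertion 2.

Finally, with probability $1-O(1/L)$ the acceptance occurs with $M=L^3$. By \eqref{eq:acc}, the accepted triple then has a law within $\tO(L^{-1/2})+C\theta_{L^3}(f)$ of $\iota$ in total variation, up to a negligible error. The mean of this bound is $\tO(L^{-1/2})$. By Lemma \ref{newton}, the law of the zero associated with the output is at mean distance $\tO(L^{-1/2})$ from the uniform law. For $C_0$ large enough, this gives assertion 3. \qed

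\end{document}
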